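\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\E}{\mathbb{E}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Localization of the resonant kicked rotor at every kick
strength:} In their reply \cite{reply} to Casati, Izrailev and Sokolov
\cite{cis}, Altland and Zirnbauer (AZ) maintain that a kicked rotor at
a quantum resonance $T=\tau/4\pi=p/L$ behaves like a disordered ring of
circumference $L$ threaded by a flux. Its states should be localized,
up to exponentially small tails, once $L$ far exceeds a length
$\xi\approx k^2/2$. Their evidence is a gradient expansion \cite{az}
designed for kick strengths $k\gg1$ and $k\tau\gg1$. Here we {\it prove}
localization on the ring, for every kick strength and every numerator
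$p$. We also bound the total width of the Bloch bands. For most $p$ the
exponent in this bound is the best possible for the class of analytic
kicks.

The bands and the resulting quadratic growth of the energy were found
by Izrailev and Shepelyansky \cite{is}. Field theory predicts widths of
order $e^{-L/\xi}$ \cite{ta}. The closest rigorous work is that of
Guarneri \cite{gua}. He showed that no band of a primitive resonance is
flat, and that for prime order the leading coefficient of the bandwidth
as $k\to0$ is exponentially small in the order. We know of no proof
that the widths even tend to zero as $L\to\infty$ at fixed $k$. For
typical irrational $T$, Bourgain \cite{bou} proved localization at
small $k$, and Shi and Wen \cite{sw} proved it at all couplings for the
nearest-neighbor tangent model (see also \cite{skew}). The theorems of
\cite{bou,sw} exclude rational $T$.

Let us fix the model. Given $K,\rho>0$, let ${\cal V}$ be the set of
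$2\pi$-periodic functions $V$, real on the real axis, that are
holomorphic with $|V|\le K$ for $|{\rm Im}\,\theta|<2\rho$. Any kick
$k\cos\theta$ belongs to such a class. Write $e(x)=e^{2\pi ix}$ and
$W=e^{-iV}$. The Floquet operator on $\ell^2(\mathbb Z)$ is
$U=e(-T\hat l^2)W(\hat\theta)$, where
$e^{i\hat\theta}|l\rangle=|l+1\rangle$. For $T=p/L$ in lowest terms, the
ring with flux $a$ is $U_a=e(-T\hat l^2)W(\hat\theta+a)$ on
$\ell^2(\mathbb Z/L\mathbb Z)$. By Bloch's theorem the spectrum of $U$
is the union of those of $U_a$ over real $a$. For powers and resolvents,
\begin{equation}
\langle l|f(U)|l'\rangle=\int_0^{2\pi}\frac{da}{2\pi}\,
e^{-i(l-l')a}\langle l|f(U_a)|l'\rangle . \label{bloch}
\end{equation}
The spectral determinant $\chi(z,a)=\det(1-zU_a)$ has period $2\pi/L$
in $a$, since this shift is a gauge transformation.

Our result is the following. {\it Let $0<\epsilon\le1/4$. There are
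$\gamma,c,L_0>0$, depending only on $K,\rho,\epsilon$, such that
{\rm (A)--(D)} hold for all $V\in{\cal V}$, all $L\ge L_0$ and all $p$
coprime to $L$, with $\delta=\exp(-cL^{1/4})$.

{\rm (A)} For $|z|\le1$ and real $a$, one has
$|\chi(z,a)-\chi(z,0)|\le e^{-\gamma L}$.

{\rm (B)} For all $l,l'$ and all times $t\ge0$,
\[
|\langle l|U^t|l'\rangle|\le e^{-\gamma(|l-l'|-\epsilon L-\delta t)} .
\]

{\rm (C)} The spectrum of $U$ lies in a subset $\Sigma$ of the unit
circle of total length at most $\delta$. For all other $\lambda$ on the
circle,
\[
|\langle l|(\lambda-U)^{-1}|l'\rangle|\le e^{-\gamma(|l-l'|-\epsilon L)} .
\]

{\rm (D)} Each $\lambda$ in the spectrum of $U$ is within
$e^{-\gamma L/m}$ of an eigenvalue of $U_0$, where $m\ge1$ is the number
of eigenvalues of $U_0$ within $\delta$ of $\lambda$.

{\rm (E)} Moreover, for each $\kappa\in(0,1/2)$ there is an $\alpha>0$
such that, for large $L$ and all but $L^{1-\alpha}$ numerators
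$p\bmod L$, {\rm (B)} and {\rm (C)} hold for all $V\in{\cal V}$ with
$\delta$ replaced by $\delta'=\exp(-L^{1/2-\kappa})$.}

Summing (C) over periodic images gives the exponential tails of the
Green function on the ring. By (B),
$\|\hat lU^t|0\rangle\|\le\epsilon L+\delta t+O(1)$, so the coefficient
of $t^2$ in $\langle\hat l^2\rangle$ is at most $\delta^2$.

The exponent $1/2$ in (E) {\it cannot be raised}. Take $L=n^2$, any $p$,
and $V=Ke^{-2\rho n}\cos n\theta\in{\cal V}$. The sites divisible by $n$
span an invariant subspace on which $U=W$. The spectrum therefore
contains an arc of length $2Ke^{-2\rho\sqrt L}$. Nor can the decay in
(A) be faster than exponential. For $V=Ke^{-2\rho L}\cos L\theta$ and
odd $L$, the coefficient of $z$ in $\chi$ is a Gauss sum of modulus
$\sqrt L$ times $\exp(-iKe^{-2\rho L}\cos La)$.

The proof has four steps. We exclude ballistic motion on average over
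the quasi-momentum, bound $\chi$ and its cofactors at complex flux,
bound $\chi$ from below, and count nearly degenerate levels. Constants
$C$ depend only on $K,\rho,\epsilon$ and, in the last step, $\kappa$.
The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$.

\medskip
{\it Why is there no ballistic motion on average?} In this step $T$ is
any real number, and $U$ stands for
$U(y)=e(-T\hat l^2-y\hat l)W(\hat\theta)$ with
$y\in\mathbb R/\mathbb Z$. With $S=e^{i\hat\theta}$,
\begin{equation}
S^{-l}U(y)S^l=e(-Tl^2-yl)\,U(y+2Tl). \label{cov}
\end{equation}
Call a bounded measurable family $B(y)$ covariant if
$S^{-1}B(y)S=B(y+2T)$, and put
$\av B=\int_0^1\langle0|B(y)|0\rangle dy$. Shifting $y$ gives
$\av{B^*B}=\av{BB^*}$, even if covariance holds only up to a scalar
phase. Hence $\av\cdot$ is a faithful trace on covariant families, and
it is invariant under $B\mapsto U^{-1}BU$. The force
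$F=U^{-1}\hat lU-\hat l=-V'(\hat\theta)$ then has a power spectrum $\nu$,
an even positive measure on the circle defined by
\[
\av{F_tF}=\int e^{it\omega}d\nu(\omega),\qquad F_t=U^{-t}FU^t .
\]
We claim that
\begin{equation}
\lim_{\omega\to0}\ \sup_{T,\,V\in{\cal V}}\nu([-\omega,\omega])=0 .
\label{drude}
\end{equation}
Each $\av{F_tF}$ is continuous in $(T,V)$, and
$(\mathbb R/\mathbb Z)\times{\cal V}$ is compact by Montel's theorem. If
(\ref{drude}) failed, then $\nu$ would have an atom at $0$ for some
limit point $(T,V)$. So we may fix $T$ and $V$ and show $\nu(\{0\})=0$.
The idea is that a wave traveling without reflection would be a zero
mode of a rotor damped on one half-line and amplified on the other, and
that analyticity forbids such a mode \cite{ideas}.

Let $\Lambda$ project on $l\ge0$, and let $\Lambda'=1-\Lambda$. The
current
\[
J=U^{-1}\Lambda U-\Lambda=i\int_0^1e^{isV}[V,\Lambda]e^{-isV}ds
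\]
is independent of $y$, and its entries decay exponentially in
$|l|+|l'|$. For $0<r<1$ and $|z|=1$ put
\[
Q=(1-r^2)|1-rzU|^{-2}=\sum_{t\in\mathbb Z}r^{|t|}z^tU^t,\qquad
M=Q^{1/2}JQ^{1/2}.
\]
The operator $X=\Lambda+r\Lambda'-z(r\Lambda+\Lambda')U$ obeys
\begin{equation}
X^*X=|1-rzU|^2-(1-r^2)J=|1-rzU|\,(1-M)\,|1-rzU| . \label{XX}
\end{equation}
Thus $M\le1$. Exchanging $\Lambda$ and $\Lambda'$ gives $M\ge-1$. Let
$\mu$ be the top of the spectrum of $M$, let $h(s)=-\log(1-s)-s\ge0$,
and let $\E$ denote the uniform average over $z$ and $y$. We show that
\begin{equation}
\E\,h(\mu)\le-\log\det(1-J)<\infty\qquad\mbox{for all }r. \label{ent}
\end{equation}

First replace $V$ by its compression $V_n$ to $|l|\le n$, and work in
that block. Multiply each row $l<0$ of $X$ by the phase
$-z^{-1}e(Tl^2+yl)$. Put $u=e(-y)/z$, so that $(z,u)$ is uniform on the
torus. Row $l$ is now the corresponding row of $\Lambda+\Lambda'W$ plus
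a constant vector times a monomial. The monomial is $z^{l+1}u^l$ for
$l\ge0$ and $z^{|l|-1}u^{|l|}$ for $l<0$. The determinant is therefore a
{\it polynomial} in $(z,u)$, equal to $\det(\Lambda+\Lambda'W)$ at the
origin. Subharmonicity in each variable gives
\[
\E\log|\det X|^2\ge\log|\det(\Lambda+\Lambda'W)|^2=\log\det(1-J).
\]
Also $\E\log|\det(1-rzU)|=0$ and $\E\Tr M=\Tr J=0$. So (\ref{XX}) yields
$\E\Tr h(M)\le-\log\det(1-J)$. As $n\to\infty$, $V_n\to V$ strongly and
$[V_n,\Lambda]\to[V,\Lambda]$ in trace norm. Hence $J$ and $M$ converge
in trace norm, and Fatou's lemma gives the first inequality in
(\ref{ent}).

For the second, suppose $J\psi=\psi$. Then $\Lambda\psi=0$ and
$\Lambda'W\psi=0$. Split $V=V_++V_-$ into nonnegative and negative
Fourier modes. The vector $e^{-iV_-}\psi=e^{iV_+}W\psi$ is supported both
in $l<0$ and in $l\ge0$, so $\psi=0$. This proves (\ref{ent}).

Now assume $\nu(\{0\})>0$. The family $(U^{-t}\hat lU^t-\hat l)/t$ is an
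average of $|t|$ consecutive $F_s$. By the mean ergodic theorem it
converges in the norm $\av{B^*B}^{1/2}$, to the {\it same} limit $v$ for
$t\to+\infty$ and $t\to-\infty$. This velocity is bounded, self-adjoint
and covariant, and it commutes with $U$. It satisfies
$\av{v^2}=\nu(\{0\})$ and $\av v=\av F=0$. Its spectral projection $\Pi$
on $(0,\infty)$ therefore has $\av{\Pi F}=\av{\Pi v}>0$. Since
$\sum_nS^nJS^{-n}=F$ entrywise and $\int\Pi\,dy$ commutes with $S$,
\begin{equation}
\int_0^1\Tr(J\Pi)\,dy=\av{\Pi F}>0 . \label{curr}
\end{equation}

Let $\varphi=\Pi|0\rangle$ and $P_t=\int\|\Lambda U^t\varphi\|^2dy$. On
$L^2(dy;\ell^2)$ the operators $U^{-t}\hat lU^t/t$ converge to $v$ on all
vectors with finitely many nonzero, bounded components. These form a
core for $v$, so the convergence holds in the strong resolvent sense.
The spectral measure of $v$ in $\varphi$ is carried by $(0,\infty)$.
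Hence $P_t\to\av\Pi$ as $t\to+\infty$ and $P_t\to0$ as $t\to-\infty$.
Testing $1-M$ on $Q^{1/2}\varphi$ and using Abel's theorem, we get
\begin{equation}
\E\,[(1-\mu)\langle\varphi|Q|\varphi\rangle]\le
\av\Pi-\sum_tr^{2|t|}(P_{t+1}-P_t)\longrightarrow0\qquad(r\to1).
\label{test}
\end{equation}
For almost every $(z,y)$, the Poisson integral
$\langle\varphi|Q|\varphi\rangle$ tends to the density of the absolutely
continuous part of the spectral measure of $U$ in $\varphi$. If this
density were positive on a set of positive measure, (\ref{test}) would
force $\mu\to1$ in measure there, contrary to (\ref{ent}). So the
spectral measure is singular for almost every $y$. By (\ref{cov}) the
same holds for every $\Pi|l\rangle$. Thus the signed measure
$\Omega\mapsto\Tr(J\Pi1_\Omega(U))$ is singular.

But this measure is also absolutely continuous. Its Poisson integral is
$\Tr(M\Pi)$, which is bounded in modulus by $\|M\|_1$. Split $J=J'+J''$
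into self-adjoint parts, with $J'$ of finite rank $n$ and $\|J''\|_1$ as
small as we please, and split $M=M'+M''$ accordingly. Compressing
$M'=M-M''$ to its own range gives $\|M'\|_1\le n+\|M''\|_1$. Hence
$\|M\|_1\le n+2\Tr(Q|J''|)$, and the last trace has $z$-average
$\|J''\|_1$. The Poisson integrals are thus uniformly integrable, which
implies absolute continuity. The measure therefore vanishes for almost
every $y$. This contradicts (\ref{curr}) and proves (\ref{drude}).

\medskip
{\it How does this control a finite ring?} We make the flux complex
\cite{ideas2}. For the last step we need a wider family of rings. Call
$(N,T,y)$ admissible if $|T-b/N|\le N^{-2}$ for some $b$ coprime to $N$.
Label $\mathbb Z/N\mathbb Z$ by the integers in $I_N=(-N/2,N/2]$, and
set $U_a=e(-T\hat l^2-y\hat l)W(\hat\theta+a)$ and $\chi=\det(1-zU_a)$.
Formula (\ref{bloch}) holds for the operator on $\ell^2(\mathbb Z)$ whose
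free phases are repeated with period $N$. The resonant ring is
$(L,p/L,0)$. For integers $d\ne0$ and real $x$, Weyl's inequality
\cite{weyl} reads
\begin{equation}
\Big|\sum_{l\in I_N}e(dTl^2+xl)\Big|\le C(|d|N\log N)^{1/2}. \label{weyl}
\end{equation}

Let $s,s'$ be fixed integers. Let $f_1,f_2$ have Fourier coefficients
bounded by $Ce^{-\rho|n|}$. On the ring, these functions and $F$ are
evaluated at $\hat\theta+a$. As $N\to\infty$, uniformly in admissible
rings, in $V$ and in real $a$,
\begin{equation}
\begin{aligned}
\Tr(U_a^sf_1U_a^{s'}f_2)&=o(N)\qquad(s+s'\ne0),\\
\Tr(U_a^{-s}FU_a^sF)&=N\av{F_sF}+o(N).
\end{aligned}\label{tr}
\end{equation}
To see this, expand all functions of the angle in Fourier series. This
gives a sum over sequences of jumps, with weights dominated by a fixed
summable sequence, so it suffices to treat one sequence. For large $N$
it contributes only if its jumps add up to zero. All but $O(1)$ starting
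points $l$ keep the path inside $I_N$. Its phase is then
$e(-d(Tl^2+yl)-j(2Tl+y)-j'T)$, where $d=s+s'$ and the integers $j,j'$
depend only on the jumps. For $d\ne0$ use (\ref{weyl}). For $d=0$ and
$j\ne0$, replacing $T$ by $b/N$ shows that the sum over $l$ is $O(1)$.
The terms with $d=j=0$ are exactly those that survive the $y$-integral
in $\av{F_sF}$.

For real $a$ and $g$ with $|g|\le\rho$, write $U_{a+ig}=U_a(1+G)$. Here
$G(\theta)=W(\theta+ig)/W(\theta)-1$ obeys $|G+gF|\le C_1g^2$. Let
$|z|=1$ and $r=1-\eta\in[1/2,1)$, and define
\[
R=(1-rzU_a)^{-1},\qquad H=|R|^{1/2},\qquad Z=H^{-1}RzU_a(\eta+G)H .
\]
Then $1-zU_{a+ig}=R^{-1}H(1-Z)H^{-1}$. Applying $s\le e^{(s^2-1)/2}$ to
the singular values of $1-Z$ gives Carleman's bounds for the determinant
and the adjugate,
\[
|\det(1-Z)|,\quad e^{-1/2}\|\adj(1-Z)\|\ \le\
\exp\big(-{\rm Re}\Tr Z+\tfrac12\|Z\|_2^2\big).
\]
In passing to $1-zU_{a+ig}$, both bounds acquire the factor
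$|\det R^{-1}|$. The second also acquires $\|H\|\|H^{-1}R\|\le1/\eta$.
Since $H^{-1}RzU_a$ is a unitary times $H$,
\[
\|Z\|_2\le|g|\,\|HFH\|_2+(\eta+C_1g^2)\|R\|_2 .
\]
At fixed $\eta$, the operators $R$, $|R|$, $|R|^2$ and $\log R$ are
absolutely convergent Fourier series in $zU_a$. So (\ref{tr}) shows that
$\log\det R$ and $\Tr Z$ are $o(N)$, that $\|R\|_2^2\le N/\eta+o(N)$, and
that
\[
\|HFH\|_2^2=\Tr(|R|F|R|F)=N\,{\cal I}(\eta)+o(N),
\]
where
\begin{equation}
{\cal I}(\eta)=\int d\nu(\omega)\int_{-\pi}^{\pi}
\frac{dx/2\pi}{|1-re^{ix}|\,|1-re^{i(x+\omega)}|}
\le C\int_{-\pi}^{\pi}\frac{\log(1+|\omega|/\eta)}{|\omega|}\,d\nu(\omega).
\label{I}
\end{equation}
The last inequality uses $|1-re^{ix}|\ge(\eta+|x|)/C$ for $|x|\le\pi$,
and its constant is absolute. Altogether, $|\chi(z,a+ig)|$ and
$\|\adj(1-zU_{a+ig})\|$ are at most
\begin{equation}
\exp\Big(N\big[\,g^2{\cal I}(\eta)+(\eta+C_1g^2)^2/\eta\,\big]+o(N)\Big).
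\label{growth}
\end{equation}

By (\ref{drude}) and (\ref{I}), $\eta{\cal I}(\eta)\to0$ as $\eta\to0$,
uniformly in $T$ and $V$. Take $\eta=\epsilon\gamma/8$ and
$|g|\le4\gamma$. The square bracket is then at most
\begin{equation}
\gamma\Big[16\gamma\,{\cal I}(\epsilon\gamma/8)
+\frac\epsilon8\big(1+128C_1\gamma/\epsilon\big)^2\Big]. \label{choice}
\end{equation}
We fix $\gamma\le\rho/4$ so small that this is below $\epsilon\gamma/6$.
For large $N$, the determinant and the adjugate of $1-zU_a$ are then
bounded by $e^{\epsilon\gamma N/4}$ in the strip
$|{\rm Im}\,a|\le4\gamma$. By the maximum principle this holds for all
$|z|\le1$.

The ring topology now enters. Only the harmonics $e^{inNa}$ occur in
$\chi$, and their coefficients are at most
$e^{\epsilon\gamma N/4-4|n|\gamma N}$. Summing over $n\ne0$,
\begin{equation}
|\chi(z,a)-\chi(z,0)|\le e^{-2\gamma N}\qquad
(|z|\le1,\ |{\rm Im}\,a|\le\gamma). \label{flux}
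\end{equation}
This proves (A). Call a point $z$ of the closed unit disc {\it regular}
if $|\chi(z,0)|\ge e^{-\epsilon\gamma N/2}$. For such $z$, Cramer's rule
and (\ref{flux}) give
\begin{equation}
\|(1-zU_a)^{-1}\|\le e^{\epsilon\gamma N}\qquad(|{\rm Im}\,a|\le\gamma).
\label{res}
\end{equation}
Shifting the contour in (\ref{bloch}) bounds the resolvent on
$\ell^2(\mathbb Z)$ entrywise by $e^{\epsilon\gamma N-\gamma|l-l'|}$.
Summing over periodic images,
\begin{equation}
|\langle0|(1-zU_0)^{-1}|l\rangle|\le Ce^{\epsilon\gamma N-\gamma|l|}
\qquad(l\in I_N). \label{green}
\end{equation}

\medskip
{\it Which points are regular?} We show that the eigenvalues $\lambda_j$
of $U_0$ are evenly spread. The route, through closed paths, Parseval's
identity and quadratic exponential sums, is the one used for the tangent
model in \cite{sw}.

Let $1\le t\le N^{1/4}$ and
$A(y)=\langle0|U(y)^t|0\rangle=\sum_jA_je(jy)$. Paths of total length
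above $\sqrt N$ have total weight at most $e^{Ct-\rho\sqrt N}$. Treating
the sites within $\sqrt N$ of the ends of $I_N$ trivially and using
(\ref{cov}), we get
\begin{equation}
\Tr U_0^t=\sum_jA_j\sum_{l\in I_N}e\big(j(y+2Tl)-t(Tl^2+yl)\big)
+O(\sqrt N). \label{paths}
\end{equation}
We have $|A|\le1$ and
$|A'|\le2\pi\sum_{s=1}^t\|\hat lU(y)^s|0\rangle\|\le Ct^2$. Hence
$\sum_j(1+j^2/t^4)|A_j|^2\le C$. By Cauchy--Schwarz, for each divisor
$t_1$ of $t$,
\[
\sum_{j:\ t_1|2j}|A_j|\le Ct/\sqrt{t_1}.
\]
With $t_1=1$ and (\ref{weyl}) this gives
$|\Tr U_0^t|\le Ct^{3/2}(N\log N)^{1/2}$. For the resonant ring take
$t_1=\gcd(t,L)$. The inner sum in (\ref{paths}) is then a complete Gauss
sum, of modulus at most $\sqrt{2t_1L}$. The shift $l\to l+L/t_1$ shows
that it vanishes unless $t_1|2j$. So $|\Tr U_0^t|\le Ct\sqrt L$.

By the Erd\H os--Tur\'an inequality \cite{kn}, the number of $\lambda_j$
in any arc differs from its uniform value by at most
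$C(N/t_0+\sum_{t\le t_0}|\Tr U_0^t|/t)$. Take $t_0=\lfloor N^\zeta\rfloor$,
with $\zeta=1/4$ for the resonant ring and $\zeta=1/6$ in general. The
error is then at most $CN^{1-\zeta}$. For $|z|<1$, the function
$\lambda\mapsto\arg(1-z\lambda)$ on the circle has mean zero and total
variation at most $2\pi$. Integration by parts gives
\[
|{\rm Im}\log\chi(z,0)|\le C_2N^{1-\zeta}=:1/\beta .
\]
Thus $\Psi=\chi(\cdot,0)^{-\beta}$ is analytic in the disc, with
$\Psi(0)=1$ and $|\arg\Psi|\le1$. It follows that
$|\Psi(z)|\le2/(1-|z|)$. Since $|\Psi|\le2\,{\rm Re}\,\Psi$, the mean of
$|\Psi|$ on the unit circle is at most $2$. Put $c=\epsilon\gamma/(8C_2)$
and $\delta=\exp(-cN^\zeta)$. We conclude that
\begin{equation}
|\chi(z,0)|\ge e^{-\epsilon\gamma N/4} \label{low}
\end{equation}
for all $|z|\le1-2\delta^2$, and on the unit circle outside a set of
length $4\pi\delta^2$.

Return to the resonant ring. Statement (C) follows from (\ref{res}), with
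$\Sigma$ the set of $\lambda$ for which $1/\lambda$ is not regular.
Cauchy's estimate on $|z|=1-2\delta^2$ gives
$\|U_a^t\|\le e^{\epsilon\gamma L+\gamma\delta t}$ for
$|{\rm Im}\,a|\le\gamma$, and (\ref{bloch}) then gives (B). Next let
$|\lambda|=1$ and apply (\ref{low}) at $z=(1-2\delta^2)/\lambda$. The
factor $|1-z\lambda_j|$ is at most $1$ if $|\lambda-\lambda_j|\le\delta$,
and at most $(1+2\delta)|\lambda-\lambda_j|$ otherwise. Hence
\begin{equation}
\prod_{|\lambda-\lambda_j|>\delta}|\lambda-\lambda_j|
\ge\tfrac12e^{-\epsilon\gamma L/4}. \label{far}
\end{equation}
If $\lambda$ is in the spectrum of $U$, the product over all $j$ is at
most $e^{-2\gamma L}$, by (\ref{flux}). The $m$ remaining factors then
have a product of at most $e^{-\gamma L}$. This proves (D).

\medskip
{\it How large can $m$ be?} Let $\kappa'=\kappa/5$, and let
$\alpha\le1/20$ be small. By Dirichlet's theorem there is a reduced
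fraction $b/N$ with $N\le L^{4\alpha}$ and
$|p/L-b/N|\le1/(NL^{4\alpha})$. We discard the numerators for which
$N<L^{2\alpha}$. There are at most
$2L^{1-2\alpha}+L^{4\alpha}\le L^{1-\alpha}$ of them. For the others we
show that, for every $\lambda$ on the circle, the number $m$ of
$\lambda_j$ within $\delta=\exp(-cL^{1/4})$ of $\lambda$ obeys
\begin{equation}
m\le L^{1/2+4\kappa'}. \label{cluster}
\end{equation}

Attach to each site $n\bmod L$ the small admissible ring $(N,T,2Tn)$.
Call $n$ good if $z_n=e(-Tn^2)/\lambda$ is regular for that ring. Let
$\psi$ be one of the $m$ orthonormal eigenvectors in question, extended
periodically. By (\ref{cov}), the restriction of $\psi(n+\cdot)$ to $I_N$
solves the equation $(1-z_nU_0)\psi=0$ of the small ring, up to an error
of at most $\delta+Ce^{-\rho(N/2-|l|)}$ at site $l$. If $n$ is good,
(\ref{green}) gives
\[
|\psi(n)|\le CNe^{\gamma N/4}(\delta+e^{-\gamma N/2})\le1/L .
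\]
Sum $|\psi(n)|^2$ over all sites and all $m$ eigenvectors. Each bad site
contributes at most $1$, and so do all good sites together. So $m$ is at
most one more than the number of bad sites.

On the unit circle, $\log|\chi(\cdot,0)|$ is concave in the angle between
consecutive zeros. Each maximal arc on which (\ref{low}) fails therefore
contains a zero. For a bad site, the point $(Tn^2,2Tn)$ of
$(\mathbb R/\mathbb Z)^2$ thus lies within $\exp(-cN^{1/6})$ of the set
\[
{\cal C}=\{(x,y):\ \chi(e(-x)/\lambda,0)=0
\mbox{ for the ring }(N,T,y)\}.
\]
This distance is smaller than any negative power of $L$. In terms of the
sines and cosines of $2\pi x$ and $2\pi y$, the set ${\cal C}$ is real
algebraic of degree $O(N^2)$. It has dimension one, since it has at most
$N$ points for each $y$.

We use two published results. The first is the Yomdin--Gromov lemma in
the form of Binyamini and Novikov \cite[Theorem 1]{bn}. A one-dimensional
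algebraic subset of $[-1,1]^4$, defined by equations of total degree
$\Delta$, is the union of $O(q\Delta^{C_3})$ images of $(0,1)$ under maps
whose derivatives up to order $q$ are bounded in terms of $q$ alone. Here
$C_3$ is absolute. The second is due to Bombieri and Pila \cite{bp}. An
absolutely irreducible plane curve of degree $d\ge2$ has
$O(L^{1/d+\kappa'})$ integer points in a square of side $L$, with a
constant depending only on $d$ and $\kappa'$.

We link them by the determinant method of \cite{bp}. Fix an integer
$d>4/\kappa'$, and let $q=(d+1)(d+2)/2$ be the number of monomials in
$x,y$ of degree at most $d$. Cover ${\cal C}$ by arcs as above, lift them
to a bounded part of the $(x,y)$ plane, and cut the parameter intervals
into pieces of length at most $L^{-\kappa'}$. If $8\alpha C_3\le\kappa'$,
there are $O(L^{2\kappa'})$ pieces. Take $q$ points of
$L^{-1}\mathbb Z^2$ within $\exp(-cN^{1/6})$ of one piece, and form the
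determinant of the $q$ monomials at these points. By divided differences
it is $O(L^{-\kappa'q(q-1)/2})$. It is also an integer multiple of
$L^{-dq}$. As $\kappa'(q-1)/2>d$, it vanishes for large $L$. All such
points near one piece therefore lie on a single curve of degree at most
$d$.

Rescale by $L$, so that site $n$ gives an integer point congruent to
$(pn^2,2pn)$ modulo $L$. Each point comes from at most two sites. Each
nonlinear component of the curve carries $O(L^{1/2+\kappa'})$ points. A
line through two or more of them has coprime integer coefficients
$u_1,u_2$, and it confines $n$ to a congruence
$u_1n^2+2u_2n\equiv{\rm const}\pmod L$. This too has
$O(L^{1/2+\kappa'})$ solutions \cite{cong}. So there are
$O(L^{1/2+3\kappa'})$ bad sites, which proves (\ref{cluster}).

Now let $z=r/\lambda$ with $1-2\delta^2<r\le1$, and suppose that
$|1-z\lambda_j|\ge\delta'^2$ for all $j$. Since
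$|1-z\lambda_j|\ge\sqrt r\,|\lambda-\lambda_j|$, the bounds (\ref{far})
and (\ref{cluster}) give
\[
|\chi(z,0)|\ge\tfrac14\,\delta'^{\,2m}e^{-\epsilon\gamma L/4}
\ge e^{-\epsilon\gamma L/2}.
\]
Together with (\ref{low}), this makes the whole disc $|z|\le1-\delta'^2$
regular, as well as the unit circle outside a set of length
$CL\delta'^2$. Repeating the derivation of (B) and (C) proves (E).

\medskip
{\it What becomes of the value $\xi\approx k^2/2$?} Our $\gamma$ comes
from compactness and is not explicit. It becomes explicit if one assumes
that the motion is at most diffusive for a finite time. Let
$V=k\cos\theta$, $D\ge\max(k^2,2)$ and
\[
1/\gamma=C_*D\log^2D ,
\]
where $C_*$ is large and depends only on $\epsilon$. {\it If
$\int_0^1\|\hat lU(y)^t|0\rangle\|^2dy\le Dt$ for
$1\le t\le8/(\epsilon\gamma)$, then {\rm (A)--(D)} hold with this
$\gamma$, provided $L\ge L_0(k,D,\epsilon)$.} Indeed, the integral equals
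$\int\sin^2(t\omega/2)\sin^{-2}(\omega/2)\,d\nu$. Hence
$\nu([-\omega,\omega])=O(D\omega)$ for $\omega\ge\eta=\epsilon\gamma/8$,
and a dyadic sum in (\ref{I}) gives ${\cal I}(\eta)=O(D\log^2\eta)$. For
$|g|\le D^{-1/2}$ we may take $C_1=O(D)$. These constants are absolute, so
(\ref{choice}) is below $\epsilon\gamma/6$ for large $C_*$. Up to the
logarithms, this is the upper bound in the heuristic law $\xi\sim D$
\cite{shep}.

In summary, the resonant rotor has exponential tails beyond a fixed
small fraction of the ring, and its spectral determinant is exponentially
insensitive to the flux. This holds at every kick strength and every
resonance of high order, with no ensemble of kicks or phases. The total
bandwidth is at most $\exp(-cL^{1/4})$, and at most
$\exp(-L^{1/2-\kappa})$ for most numerators. No bound $e^{-L/\xi}$ on the
widths can hold uniformly over analytic kicks. For the single kick
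$k\cos\theta$ we have not proved such a bound. By (D), it would follow if
the clusters of nearly degenerate levels had bounded size.

\begin{thebibliography}{99}
\bibitem{reply} A. Altland and M. R. Zirnbauer, Phys. Rev. Lett.
{\bf 80}, 641 (1998).
\bibitem{cis} G. Casati, F. M. Izrailev and V. V. Sokolov, Phys. Rev.
Lett. {\bf 80}, 640 (1998).
\bibitem{az} A. Altland and M. R. Zirnbauer, Phys. Rev. Lett. {\bf 77},
4536 (1996).
\bibitem{is} F. M. Izrailev and D. L. Shepelyansky, Theor. Math. Phys.
{\bf 43}, 553 (1980).
\bibitem{ta} C. Tian and A. Altland, New J. Phys. {\bf 12}, 043043 (2010).
\bibitem{gua} I. Guarneri, {\it On the spectrum of the resonant quantum
kicked rotor}, arXiv:0902.3896.
\bibitem{bou} J. Bourgain, Ann. of Math. {\bf 156}, 249 (2002).
\bibitem{sw} Y. Shi and L. Wen, {\it All coupling Anderson localization
in the quantum kicked rotor model}, arXiv:2611.18320.
\bibitem{skew} {\it All coupling localization for quadratic skew-shift
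Schr\"odinger operators}, arXiv:2612.36474.
\bibitem{ideas} That extended waves in a stationary one-dimensional
medium are reflectionless is the central idea of S. Kotani, in
{\it Stochastic Analysis} (North-Holland, 1984), p.~225. The use of
subharmonicity in a phase goes back to M. Herman, Comment. Math. Helv.
{\bf 58}, 453 (1983). For the operator $J$ and its link with absolutely
continuous spectrum see J. Asch, O. Bourget and A. Joye, J. Math. Phys.
{\bf 61}, 092104 (2020).
\bibitem{ideas2} Sensitivity to boundary conditions as a test of
localization is due to J. T. Edwards and D. J. Thouless, J. Phys. C
{\bf 5}, 807 (1972). Imaginary flux was used for this purpose by
N. Hatano and D. R. Nelson, Phys. Rev. Lett. {\bf 77}, 570 (1996). For
separate bounds on cofactors and determinants of long-range operators see
J. Bourgain and S. Jitomirskaya, Invent. Math. {\bf 148}, 453 (2002).
\bibitem{weyl} The squared modulus of the sum is at most
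$N+2\sum_{1\le n\le2|d|N}\min(N,1/{\rm dist}(nT,\mathbb Z))$. For
admissible $T$, each block of $N$ consecutive $n$ contributes
$O(N\log N)$. See R. C. Vaughan, {\it The Hardy--Littlewood Method}
(Cambridge, 1997), Lemma 2.2.
\bibitem{kn} L. Kuipers and H. Niederreiter, {\it Uniform Distribution of
Sequences} (Wiley, 1974), Chap.~2.
\bibitem{bn} G. Binyamini and D. Novikov, Ann. of Math. {\bf 190}, 145
(2019), arXiv:1802.07577.
\bibitem{bp} E. Bombieri and J. Pila, Duke Math. J. {\bf 59}, 337 (1989).
For points near a curve see also M. N. Huxley, Funct. Approx. Comment.
Math. {\bf 37}, 213 (2007).
\bibitem{cong} Work modulo each prime power $\ell^j$ exactly dividing $L$.
If $\ell\nmid u_1$, the congruence fixes $(u_1n+u_2)^2$ and has at most
$4\ell^{j/2}$ solutions. If $\ell\mid u_1$, then $\ell\nmid u_2$, and
Hensel's lemma (after dividing by $2$ when $\ell=2$) leaves at most four.
The total is at most $\sqrt L\prod_{\ell\mid L}4=O(L^{1/2+\kappa'})$.
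\bibitem{shep} D. L. Shepelyansky, Phys. Rev. Lett. {\bf 56}, 677 (1986).
\end{thebibliography}
\end{document}
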